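\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\fe}{\mathfrak e}
\newcommand{\e}{\mathbf e}
\newcommand{\dbar}{\bar\partial}
\newcommand{\pair}[1]{\langle #1\rangle}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
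\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Mp}{Mp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Orth}{O}
\DeclareMathOperator{\PGSp}{PGSp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Products of two Maass lifts and central spinor $L$-values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, in every even weight, the span of the products of two Maass lifts in the space of Siegel modular forms of degree two and level one. It is stable under the Hecke operators, and the eigenforms that it misses are exactly the cuspidal non-lifts whose central spinor $L$-value is zero. As a corollary, Raum's conjecture that these products span the whole space is equivalent to the non-vanishing of all these central values.
\end{abstract}

\maketitle

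\section{Introduction}
Once generators of an algebra of modular forms are known, one can ask how many factors are needed to write an arbitrary form in terms of simple ones. For $\SL_2(\ZZ)$ the answer is two: in each weight, the Eisenstein series and the products of two Eisenstein series span all modular forms (see \cite{KZ84}, and \cite{BvI26} for an elementary proof). We study this question for $\Gamma=\Sp_4(\ZZ)$.

Let $k$ be even. We write $M_k$ and $S_k$ for the spaces of Siegel modular forms and cusp forms of weight $k$ on $\Gamma$, and $\cM_k\subset M_k$ for the Maass space. For $k\geq 4$ it is spanned by the Siegel Eisenstein series $E_k$ and the Saito--Kurokawa lifts (see \cite[\S 6]{EZ85}). We put $\cM_0=\CC$, $\cM_2=0$, and define
$$
P_k=\sum_{a+b=k}\cM_a\cdot\cM_b\subset M_k.
$$
Igusa \cite{Igu62} showed that the algebra of forms of even weight is free on four generators, which can be taken to be Maass lifts. A monomial of weight $k$ in them has at least $k/12$ factors. In 2010 Raum predicted that two Maass lifts always suffice, and he checked this by computer for $k\leq 172$.

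\begin{conjecture}[Raum \cite{Rau10}]\label{conj}
The equality $P_k=M_k$ holds for every even $k$.
\end{conjecture}

Hecke operators do not respect products, so it is not even clear that $P_k$ is Hecke stable. In this paper we identify $P_k$ in all weights. Let $S_k^\circ$ be the orthogonal complement of $\cM_k\cap S_k$ in $S_k$. For a Hecke eigenform $F\in S_k^\circ$, let $L(s,F)$ be its spinor $L$-function, normalized so that the centre is $s=\frac12$. We denote by $N_k$ the span of the eigenforms $F\in S_k^\circ$ with $L(\frac12,F)=0$.

\begin{theorem}\label{MTH}
For every even $k\geq 4$, the space $P_k$ is the orthogonal complement of $N_k$ in $M_k$. In other words, it is spanned by the Siegel and Klingen Eisenstein series, the Saito--Kurokawa lifts, and the eigenforms $F\in S_k^\circ$ with $L(\frac12,F)\neq 0$.
\end{theorem}

Thus Conjecture \ref{conj} holds in weight $k$ if and only if no eigenform in $S_k^\circ$ has central value zero. Theorem \ref{MTH} is unconditional, but we do not prove this non-vanishing, and so we do not prove Conjecture \ref{conj} itself. The closest earlier result that we know is the theorem of Borisov and Gunnells \cite{BG01}: modulo Eisenstein series, their products of two Eisenstein series of weight one on $\Gamma_1(N)$ span the forms of weight two and analytic rank zero. Theorem \ref{MTH} is an analogue in degree two.

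The proof uses the theta lift $\Theta_F$ of $F\in S_k^\circ$ from $\Orth(2,3)$ to $\Mp_4$. The Rallis inner product formula shows that $\Theta_F=0$ exactly when $F\in N_k$. A seesaw identity in the sense of Kudla expresses the Petersson products of $F$ with products of two Maass lifts as periods of $\Theta_F$ over the diagonal $\HH\times\HH$. The main point is that these finitely many periods detect $\Theta_F$. If $\Theta_F$ were holomorphic, one would try to divide it by Igusa's form $\chi_5$, which vanishes on the diagonal. It is not holomorphic, but it defines a harmonic $(0,1)$-form $\omega$, as in the theory of coherent cohomology \cite{Har90}. We solve $\dbar v=\omega$ with a fractional power of $\chi_5$ as a weight, in the manner of the Kawamata--Viehweg--Nadel vanishing theorem. The solution has at most a simple pole on the diagonal. Its residue produces a cusp form $G\in P_k$ with $\pair{F,G}=\|\omega\|^2$.

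In \S\ref{Sec:prelim} we collect what we need about $\chi_5$, Maass lifts, theta lifts and the $\dbar$-equation. In \S\ref{Sec:span} we prove Theorem \ref{MTH} and give some corollaries.

\section{Preliminaries}\label{Sec:prelim}
We write $\e(x)=e^{2\pi i x}$. Inner products are linear in the first variable. Points of the Siegel upper half space $\HH_2$ are written as
$$
Z=\begin{pmatrix}\tau_1&z\\ z&\tau_2\end{pmatrix}=X+iY,\qquad Y=\begin{pmatrix}y_1&y_{12}\\ y_{12}&y_2\end{pmatrix},
$$
and $d\mu=(\det Y)^{-3}dX\,dY$ is the invariant measure.

\subsection{Igusa's form of weight five}
Let $\cF$ be Siegel's fundamental domain for $\Gamma$. On $\cF$ we have $0\leq 2y_{12}\leq y_1\leq y_2$ and $y_1\geq\sqrt3/2$. The product $\chi_5$ of the ten even theta constants is a cusp form of weight $5$ with a character of order two. Its divisor $\cH$ is the disjoint union of the $\Gamma$-translates of $\{z=0\}$, with multiplicity one, and its only zeros in $\cF$ lie on $z=0$ (see \cite[\S 9]{Kli90}). Its Fourier expansion involves only terms $\e(n\tau_1+lz+m\tau_2)$ with $n,l,m\in\frac12+\ZZ$. With a suitable normalization (see \cite{GN97}),
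\begin{align}
\chi_5&=\eta(\tau_1)^9\vartheta(\tau_1,z)\,\e(\tau_2/2)+O(\e(3\tau_2/2)),\label{eq:FJ}\\
\chi_5&=2\pi i z\,\eta(\tau_1)^{12}\eta(\tau_2)^{12}+O(z^3),\label{eq:Taylor}
\end{align}
where $\vartheta$ is the odd Jacobi theta function. The function $\|\chi_5\|=|\chi_5|(\det Y)^{5/2}$ is $\Gamma$-invariant and bounded.

Near the cusps we use the coordinates
$$
s_1=\tau_1-z,\quad s_2=\tau_2-z,\quad s_3=z,\qquad \sigma_i=\im s_i,\quad \sigma=\sigma_1+\sigma_2+\sigma_3,\quad q_i=\e(s_i).
$$
Then $Z=\sum s_i\,b_ib_i^T$ for the column vectors $b_1=(1,0)$, $b_2=(0,1)$, $b_3=(1,1)$. Every permutation of the $s_i$ is induced by a map $Z\mapsto AZA^T$ with $A\in\GL_2(\ZZ)$. We put
$$
\cR=\{\sigma_1,\sigma_2\geq \tfrac25,\ \sigma_3\geq0\},\qquad
\cR'=\{\sigma_1,\sigma_2\geq \tfrac3{10},\ \sigma_3\geq-\tfrac1{10}\}.
$$
We have $\cF\subset\cR\subset\cR'\subset\HH_2$. By ordering the $\sigma_i$, we see that $\cR'$ is covered by six $\GL_2(\ZZ)$-translates of $\{|2y_{12}|\leq y_1\leq y_2,\ y_1\geq\frac15\}$. So any part of $\cR'$ on which $X$ is bounded lies in finitely many Siegel sets. Finally we set
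$$
h=\chi_5\cdot\e\bigl(-(s_1+s_2+s_3)/2\bigr).
$$

\begin{lemma}\label{lem:h}
The function $h$ is bounded on $\cR'$. There are $c,R>0$ such that $|h|\geq c|1-q_3|$ on $\cF$ and on $\{\sigma_1,\sigma_2>R,\ \sigma_3\geq0\}$.
\end{lemma}

\begin{proof}
The exponents of each $q_i$ in $\chi_5$ are positive and lie in $\frac12+\ZZ$. Hence $h$ is a power series in $q_1,q_2,q_3$. It converges near the closed polydisc corresponding to $\cR'$, and $h_1=h/(q_3-1)$ is holomorphic there. By \eqref{eq:FJ} and the triple product formula,
$$
h_1(q_1,0,q_3)=\prod_{n\geq1}(1-q_1^nq_3^n)^{10}(1-q_1^nq_3^{n+1})(1-q_1^nq_3^{n-1}),
$$
which has no zero with $|q_1|<1$, $|q_3|\leq1$. Also $h_1$ has no zero on $\cF$, and the closure of the image of $\cF$ in the polydisc adds only points with $q_2=0$. Both lower bounds follow by compactness.
\end{proof}

\subsection{Maass lifts}
Let $M=\ZZ^5$ with the quadratic form $Q(n_1,n_2,n_3,n_4,r)=n_1n_2+n_3n_4-r^2$ of signature $(2,3)$, and let $(\lambda,\lambda)=2Q(\lambda)$. The dual lattice $M^\vee$ is obtained by allowing $r\in\frac12\ZZ$. The two classes of $M^\vee/M$ are distinguished by $Q\in\ZZ$ and $Q\in\ZZ-\frac14$. To $W=(w_{ij})\in\HH_2$ we attach the isotropic vector $\cW=(w_{11},w_{22},1,-\det W,w_{12})$. This identifies $\Gamma/\{\pm1\}$ with $\SO^+(M)$, and Siegel modular forms with orthogonal modular forms. For $\lambda\in M\otimes\RR$ we put
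$$
\lambda_W=\frac{(\lambda,\cW)}{2\sqrt{\det\im W}}.
$$
Then $2|\lambda_W|^2-Q(\lambda)$ is the majorant of $Q$ attached to $W$.

Let $\rho_1$ be the Weil representation on $\CC[M^\vee/M]$, with basis vectors $\fe_\lambda$. The space $M_{a-1/2}(\rho_1)$ of holomorphic modular forms is isomorphic to the space of Jacobi forms of weight $a$ and index one. So it is zero unless $a\geq4$ is even (see \cite{EZ85}). For such $a$ it is spanned by the Poincar\'e series
$$
\cP_{a,m}=\sum_{\gamma\in\Gamma_\infty\backslash\SL_2(\ZZ)}\bigl(\e(m\tau)\fe_{\lambda(m)}\bigr)\big|_{a-1/2,\rho_1}\gamma,\qquad 0\leq m\in\ZZ\cup(\ZZ-\tfrac14).
$$
Here $\lambda(m)$ is the class with $Q\equiv m \bmod \ZZ$, and $\Gamma_\infty$ is the stabilizer of $\infty$. The series $\cP_{a,0}$ has constant term $\fe_0$, and the others are cusp forms. For the same $a$ and $m$ we define
$$
\Omega_{a,m}(W)=\sum_{0\neq\lambda\in M^\vee,\ Q(\lambda)=m}(\lambda,\cW)^{-a}.
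$$
By the divisor bound, there are $O(T^{3+\epsilon})$ vectors of length at most $T$ in this sum. For them, $2|\lambda_W|^2$ is at least the value of the majorant. It follows that $\sum|\lambda_W|^{-a}$ converges and grows at most polynomially on $\cF$.

\begin{proposition}[see \cite{Oda77} and Theorem 14.3 in \cite{Bor98}]\label{prop:Oda}
Let $a\geq4$ be even. The forms $\Omega_{a,m}$ with $m>0$ span $\cM_a\cap S_a$, and $\Omega_{a,0}=2\zeta(a)E_a$.
\end{proposition}

Indeed, the Saito--Kurokawa lift is a theta lift, and it sends $\cP_{a,m}$ to a non-zero multiple of $\Omega_{a,m}$. For $m=0$ the primitive isotropic vectors give the terms $\pm\det(CW+D)$ of $E_a$.

\subsection{The theta lift of genus two}
Let $\rho$ be the Weil representation of $\Mp_4(\ZZ)$ on $\CC[M^\vee/M]^{\otimes2}$. It is unitary, and it restricts to $\rho_1\otimes\rho_1$ on the two copies of $\Mp_2(\ZZ)$ that preserve the diagonal. Let $\CC[t]_j$ be the space of binary forms of degree $j$ in the column vector $t=(t_1,t_2)$. For $\kappa\in\frac12+\ZZ$ we define a $\Gamma$-equivariant holomorphic bundle $\cV_{j,\kappa}$ on $\HH_2$ with fibre $\CC[t]_j\otimes\CC[M^\vee/M]^{\otimes2}$. Its invariant sections are the functions with
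$$
f(\gamma Z;t)=\det(CZ+D)^\kappa\rho(\gamma)f\bigl(Z;(CZ+D)^Tt\bigr),\qquad \gamma=\begin{pmatrix}A&B\\C&D\end{pmatrix}\in\Gamma.
$$
The product $\det(CZ+D)^\kappa\rho(\gamma)$ does not depend on the metaplectic lift of $\gamma$. We identify $\CC[t]_j$ with $\Sym^j\CC^2\subset(\CC^2)^{\otimes j}$ through $(t^Tp)^j\mapsto p^{\otimes j}$. The invariant metric on $\cV_{j,\kappa}$ is $(\det Y)^\kappa$ times the metric induced by $|p|^2=\bar p^TYp$.

We only use $\kappa=-\frac12$ and $\kappa=\frac32$. For these weights the standard formulas for $\rho$ give the following facts about an invariant section $f$.
\begin{enumerate}
\item[(W1)] It has period $4$ in each $s_i$, because $Q(M^\vee)\subset\frac14\ZZ$.
\item[(W2)] Its component $f^0$ along $\fe_0\otimes\fe_0$ is invariant under all integral translations of $Z$, and $f^0(AZA^T;At)=f^0(Z;t)$ for $A\in\GL_2(\ZZ)$.
\end{enumerate}

For $x=(\lambda,\lambda')\in(M^\vee)^2$, let $Q(x)$ be half its Gram matrix, and let $p=(\lambda_W,\lambda'_W)$. The Siegel theta function
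\begin{equation}\label{eq:theta}
\theta(Z,W;t)=(\det Y)^{3/2}\sum_x(t^Tp)^k\,\e\bigl(\tr Q(x)\bar Z\bigr)\,e^{-4\pi\bar p^TYp}\,\fe_\lambda\otimes\fe_{\lambda'}
\end{equation}
is an invariant section of $\cV_{k,-1/2}$ in $Z$, since $(t^Tp)^k$ is pluriharmonic. The \emph{theta lift} of $F\in S_k$ is the smooth invariant section
$$
\Theta_F(Z;t)=\int_{\Gamma\backslash\HH_2}\theta(Z,W;t)F(W)(\det\im W)^{k/2}\,d\mu(W).
$$

We also need its adelic description. Let $V=M\otimes\QQ$. Then $\Orth(V)=\{\pm1\}\times\SO(V)$ and $\SO(V)\cong\PGSp_4$. For every prime $\ell$, including $2$, the stabilizer $K_\ell$ of $M\otimes\ZZ_\ell$ in $\SO(V)$ corresponds to $\PGSp_4(\ZZ_\ell)$. We regard $F$ as an automorphic form $f$ on $\Orth(V)(\mathbb A)$ on which all the local elements $-1$ act trivially. Up to a constant, the components of $\Theta_F$ correspond to the automorphic forms
$$
\theta(\varphi,f)(g)=\int_{\Orth(V)(\QQ)\backslash\Orth(V)(\mathbb A)}\theta(g,u;\varphi)f(u)\,du
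$$
on $\Mp_4(\mathbb A)$. Here the finite part of the Schwartz function $\varphi$ is the characteristic function of a coset of $M^2$ in $(M^\vee)^2$, and $\varphi_\infty$ is a coefficient of $(t^Tp)^k$ times the Gaussian. We use the Rallis inner product formula in the following form.

\begin{theorem}[see \S 10 in \cite{Yam14} and \S 1.7 in \cite{GQT14}]\label{th:Rallis}
Let $\pi$ be an irreducible cuspidal representation of $\Orth(V)(\mathbb A)$ that is tempered at every place and whose theta lifts to $\Mp_0$ and $\Mp_2$ vanish. Then its theta lift to $\Mp_4$ is cuspidal. If $f=\otimes f_v\in\pi$ and $\varphi=\otimes\varphi_v$ are unramified outside $S=\{2,\infty\}$, then
$$
\|\theta(\varphi,f)\|^2=c\,L^S(\tfrac12,\pi)\,I_2I_\infty,\qquad
I_v=\int_{\Orth(V)(\QQ_v)}\pair{\varphi_v\circ u^{-1},\varphi_v}\pair{\pi_v(u)f_v,f_v}\,du.
$$
Here $c\neq0$ depends only on the normalizations, and $L^S(s,\pi)$ is the partial standard $L$-function of $\pi$.
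\end{theorem}

The standard $L$-function of $\SO(V)$ is the spinor $L$-function of $\PGSp_4$.

\subsection{Two results on the \texorpdfstring{$\dbar$}{dbar}-operator}
We give $\HH_2$ the invariant K\"ahler form $\Omega=-i\partial\dbar\log\det Y$. Local holomorphic sections of $\cV_{j,\kappa}$, viewed as functions on $\Mp_4(\RR)$, have infinitesimal character $(j+\kappa-1,\kappa-2)$. The next result is the Dolbeault version of Kuga's lemma.

\begin{theorem}[see \cite{OO67}]\label{th:OO}
On $(0,q)$-forms with values in $\cV_{j,\kappa}$, the Laplacian $\dbar\dbar^*+\dbar^*\dbar$ is a constant multiple of $\mathcal C-c_{j,\kappa}$. Here $\mathcal C$ is the Casimir operator, and $c_{j,\kappa}$ is its value at the infinitesimal character $(j+\kappa-1,\kappa-2)$.
\end{theorem}

We also need the $L^2$ existence theorem of H\"ormander and Demailly.

\begin{theorem}[see Theorem VIII.6.1 in \cite{Dem12}]\label{th:L2}
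Let $U$ be a Stein manifold of dimension $n$ with a K\"ahler form $\Omega$, not necessarily complete. Let $E$ be a Hermitian holomorphic bundle whose curvature is at least $c\,\Omega\otimes\mathrm{id}_E$ in the sense of Nakano, for some $c>0$. Then every $\dbar$-closed square integrable $E$-valued $(n,1)$-form is $\dbar$ of a square integrable $E$-valued $(n,0)$-form.
\end{theorem}

\section{The span of products of two Maass lifts}\label{Sec:span}
We fix an even weight $k\geq4$. In this section $a$ and $b$ always satisfy $a+b=k$. We first find the kernel of $F\mapsto\Theta_F$ and compute the periods of $\Theta_F$ over the diagonal. We then construct the section $v$ and study its residue.

\subsection{The kernel of the theta lift}

\begin{proposition}\label{prop:kernel}
Let $F\in S_k^\circ$. Then $\Theta_F$ is a cusp form with infinitesimal character $(k-\frac32,\frac12)$. It is zero if and only if $F\in N_k$.
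\end{proposition}

\begin{proof}
Suppose first that $F$ is an eigenform. It generates an irreducible representation $\pi$ (see \cite{NPS13}). Its archimedean component is a holomorphic discrete series with infinitesimal character $(k-\frac32,\frac12)$ in the coordinates of $\mathfrak{so}_5$. Its finite components are tempered by Weissauer \cite[Theorem 3.3]{Wei09}. The lift of $\pi$ to $\Mp_0$ vanishes because $\pi$ is orthogonal to the constants. A non-zero lift to $\Mp_2$ would give Satake parameters $\ell^{\pm1/2}$ at almost all primes $\ell$ (see \cite{PS83}), which is impossible. So Theorem \ref{th:Rallis} applies and $\Theta_F$ is cuspidal. For the pair $(\Orth_5,\Mp_4)$ the theta correspondence preserves infinitesimal characters (see \cite{Prz96}).

We take the coefficient of $t_1^k$, and we sum the formula of Theorem \ref{th:Rallis} over the four cosets of $M^2$ in $(M^\vee)^2$. The left side is zero if and only if $\Theta_F=0$, because $\CC[t]_k$ is irreducible under the maximal compact subgroup. We show that the two local factors are non-zero.

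\emph{The prime $2$.} The group $\Orth(V)(\QQ_2)$ preserves $Q$, which distinguishes the classes of $M^\vee/M$. Hence the sum of $\pair{\varphi_2\circ u^{-1},\varphi_2}$ over the four cosets is $\vol(M_2^\vee\cap uM_2^\vee)^2$, where $M_2^\vee=M^\vee\otimes\ZZ_2$. On the double coset
$$
K_2\operatorname{diag}(2^m,2^{-m},2^n,2^{-n},1)K_2,\qquad m\geq n\geq0,
$$
this is a fixed multiple of $2^{-2(m+n)}$. For any prime $\ell$, let $\lambda_{m,n}$ be the eigenvalue of the corresponding double coset on the spherical representation with Satake parameters $\alpha^{\pm1},\beta^{\pm1}$. Then
$$
\sum_{m\geq n\geq0}\lambda_{m,n}T^{m+n}
=\frac{(1-T^2)(1-\ell^2T^2)}{\prod_\pm(1-\ell^{3/2}\alpha^{\pm1}T)(1-\ell^{3/2}\beta^{\pm1}T)}.
$$
For odd $\ell$ this is the unramified computation of the doubling method \cite{GPSR87}. By Macdonald's formula, $\lambda_{m,n}$ is a Laurent polynomial in $\ell^{1/2},\alpha,\beta$ that does not depend on $\ell$. So the identity also holds for $\ell=2$. Since $|\alpha|=|\beta|=1$, the series converges at $T=2^{-2}$ to a non-zero value.

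\emph{The real place.} The integrand of $I_\infty$ is supported on $\pm\SO(V)(\RR)^0$. It is invariant under $-1$, and on both sides under $\SO(2)\times\SO(3)$, because $\varphi_\infty$ and $f_\infty$ transform by opposite characters. Let $u$ be the product of two commuting hyperbolic rotations with parameters $r_1,r_2$, and put $c_i=\cosh r_i$. The normalized matrix coefficient of $f_\infty$ is $(2/(c_1+c_2))^k$.

In orthonormal coordinates for the majorant, with $\xi_1,\xi_2$ on the positive plane, we have
$$
\varphi_\infty(\lambda,\lambda')=(\xi_1+i\xi_2)(\lambda)^k\,e^{-\pi|\lambda|^2-\pi|\lambda'|^2}.
$$
The Gaussian $e^{-\pi|\lambda|^2-\pi|u^{-1}\lambda|^2}$ has mass proportional to $(c_1c_2)^{-1}$. With respect to it, $\xi_i$ and $\xi_i\circ u^{-1}$ have variance $1/(4\pi)$ and covariance $1/(4\pi c_i)$. Wick's formula gives
$$
\frac{\pair{\varphi_\infty\circ u^{-1},\varphi_\infty}}{\|\varphi_\infty\|^2}=\Bigl(\frac{c_1^{-1}+c_2^{-1}}2\Bigr)^k(c_1c_2)^{-2}.
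$$
The integrand is therefore a positive multiple of $(c_1c_2)^{-k-2}$, and $I_\infty>0$.

This proves the proposition for eigenforms. By Howe duality \cite{GT16}, the cuspidal lifts of eigenforms with different eigenvalues are orthogonal. The general case follows.
\end{proof}

\subsection{Periods over the diagonal}
We write
\begin{equation}\label{eq:components}
\Theta_F\big|_{z=0}=\sum_{a}\binom ka\Theta_{F,a}(\tau_1,\tau_2)\,t_1^at_2^b.
\end{equation}
Then $\Theta_{F,a}$ transforms with weights $(a-\frac12,b-\frac12)$ and representation $\rho_1\otimes\rho_1$. For $F\in S_k^\circ$ it is rapidly decreasing, since $\Theta_F$ is a cusp form. So it has a Petersson product with every element of $M_{a-1/2}(\rho_1)\otimes M_{b-1/2}(\rho_1)$.

\begin{proposition}\label{prop:seesaw}
Let $F\in S_k^\circ$, and let $a,b\geq4$ be even. Then
$$
\pair{\Theta_{F,a},\cP_{a,m}\otimes\cP_{b,n}}=(2\pi)^{-k}(a-1)!\,(b-1)!\,\pair{F,\Omega_{a,m}\Omega_{b,n}}.
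$$
\end{proposition}

\begin{proof}
On $z=0$ the coefficient of $\binom kat_1^at_2^b$ in \eqref{eq:theta} is $\theta_a(\tau_1)\otimes\theta_b(\tau_2)$, where
$$
\theta_a(\tau)=y^{3/2}\sum_{\lambda\in M^\vee}\lambda_W^a\,\e(Q(\lambda)\bar\tau)\,e^{-4\pi y|\lambda_W|^2}\fe_\lambda,\qquad y=\im\tau.
$$
We unfold the two Poincar\'e series. Integration over the real part of $\tau_1$ selects the vectors with $Q(\lambda)=m$, and $\lambda=0$ contributes nothing. Integration over $y_1$ then gives
$$
\sum_\lambda\lambda_W^a\int_0^\infty y^{a-1}e^{-4\pi y|\lambda_W|^2}dy
=\frac{(a-1)!}{(2\pi)^a}(\det\im W)^{a/2}\,\overline{\Omega_{a,m}(W)}.
$$
The variable $\tau_2$ is treated in the same way. We may exchange the integrals over $y_1,y_2$ with the one over $W$, because $\sum|\lambda_W|^{-a}$ has polynomial growth and $F$ is a cusp form.
\end{proof}

\subsection{A primitive with a pole on the diagonal}
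We fix $F\in S_k^\circ$. The matrix of $(0,1)$-forms $B=Y^{-1}\,d\bar Z\,Y^{-1}$ transforms by $B\mapsto(CZ+D)B(CZ+D)^T$. Therefore
$$
\omega=\bigl(B_{22}\,\partial_{t_1}^2-2B_{12}\,\partial_{t_1}\partial_{t_2}+B_{11}\,\partial_{t_2}^2\bigr)\Theta_F
$$
is a $\Gamma$-invariant $(0,1)$-form with values in $\cV=\cV_{k-2,3/2}$. It is zero only if $\Theta_F=0$.

The infinitesimal character attached to $\cV$ is $(k-\frac32,-\frac12)$, which is Weyl conjugate to that of $\Theta_F$. By Theorem \ref{th:OO}, the form $\omega$ is harmonic. It is rapidly decreasing together with all its derivatives, so integration by parts gives
\begin{equation}\label{eq:harmonic}
\dbar\omega=0,\qquad\dbar^*\omega=0.
\end{equation}

\begin{proposition}\label{prop:primitive}
There is a smooth $\Gamma$-invariant section $v$ of $\cV$ on $\HH_2\setminus\cH$ such that $\dbar v=\omega$, the product $\chi_5v$ is smooth on $\HH_2$, and
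\begin{equation}\label{eq:L2}
\int_{\Gamma\backslash\HH_2}|v|^2\,\|\chi_5\|^{4/5}\,d\mu<\infty.
\end{equation}
\end{proposition}

\begin{proof}
Let $U=\Gamma(4)\backslash(\HH_2\setminus\cH)$. This is the complement of the zero set of the cusp form $\chi_5^2$ in the Satake compactification. So it is a smooth affine variety, and hence Stein. We view $\omega$ as a $(3,1)$-form with values in $E=\cV\otimes K_U^{-1}$, and we multiply the invariant metric of $E$ by
$$
\|\chi_5\|^{4/5}=|\chi_5|^{4/5}(\det Y)^2.
$$
This factor is bounded, so $\omega$ remains square integrable.

We compute the curvature. The entries of $Y$ are pluriharmonic. Hence the Nakano curvature form of the metric $\bar p^TYp$ on $\CC^2$, evaluated on a tensor $\sum_i\partial_{s_i}\otimes p_i$, is
$$
\Bigl|Y^{-1/2}\sum_i\frac{\partial Y}{\partial s_i}\,p_i\Bigr|^2\geq0,
$$
where the norm is Euclidean. Nakano semipositivity passes to tensor powers and to orthogonal holomorphic direct summands, and thus to $\Sym^{k-2}\CC^2$. The unitary local system $\rho$ and the factor $|\chi_5|^{4/5}$ have no curvature on $U$. The metric on $K_U^{-1}$ is a constant multiple of $(\det Y)^{-3}$. What remains is the power $\frac32-3+2=\frac12$ of $\det Y$. So the curvature of $E$ is at least $\frac12\Omega\otimes\mathrm{id}_E$.

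Theorem \ref{th:L2} gives a solution of $\dbar v=\omega$ on $U$ with finite weighted norm. It is smooth because $\omega$ is. We make it $\Gamma$-invariant by averaging over $\Gamma/\Gamma(4)$.

Near a point of $\cH$ we choose a smooth section $v'$ with $\dbar v'=\omega$. Then $\chi_5(v-v')$ is holomorphic outside $\cH$, and it is locally square integrable by \eqref{eq:L2}. So it extends holomorphically, and $\chi_5v$ is smooth.
\end{proof}

The estimate \eqref{eq:L2} allows $v$ to grow exponentially at the cusps. We now show that the allowed rate is too small for any growth to occur.

\begin{proposition}\label{prop:bounded}
The components of $hv$, in the basis given by the monomials in $t$ and the vectors $\fe_\lambda\otimes\fe_{\lambda'}$, are bounded on $\cR$.
\end{proposition}

\begin{proof}
Let $f$ be such a component. It is smooth on $\HH_2$, and it has period $4$ in each $s_i$ by (W1). On $\cR'$ the invariant metrics and the Euclidean ones agree up to factors that are polynomial in $\sigma$. We have $\dbar(hv)=h\omega$, where $h$ is bounded and $\omega$ is rapidly decreasing. Hence
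\begin{equation}\label{eq:dbarf}
|\partial f/\partial\bar s_i|\leq C(1+\sigma)^{-2}\qquad\text{on }\cR'.
\end{equation}
Since $|\chi_5|=|h|e^{-\pi\sigma}$ and $h$ is bounded, we also have
$$
|hv|^2e^{-4\pi\sigma/5}\leq C|v|^2|\chi_5|^{4/5}\qquad\text{on }\cR'.
$$
Any part of $\cR'$ with bounded $X$ maps to $\Gamma\backslash\HH_2$ with bounded multiplicity. So \eqref{eq:L2} bounds the $L^2$-norm of $f$ on the Euclidean ball of radius $\frac1{10}$, in the coordinates $s_i$, around any point of $\cR$. The value of $f$ at the centre is controlled by this norm and by the supremum of $|\dbar f|$ on the ball. We obtain, for some $N$,
\begin{equation}\label{eq:apriori}
|f|\leq C(1+\sigma)^Ne^{2\pi\sigma/5}\qquad\text{on }\cR.
\end{equation}

Now we fix two of the coordinates. We regard $f$ as a function of $w=\e(s_i/4)$, where $s_i$ is the remaining one. It is defined on a punctured disc $0<|w|\leq r$ with $r\leq1$. By \eqref{eq:dbarf} and \eqref{eq:apriori},
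$$
\Bigl|\frac{\partial f}{\partial\bar w}\Bigr|\leq\frac{C'}{|w|\,(1+|\log|w||)^2},\qquad f=O\bigl(|w|^{-9/10}\bigr),
$$
where $C'$ does not depend on the two fixed coordinates. Let $f_1$ be the Cauchy transform of $\partial f/\partial\bar w$ on the disc. The integral
$$
\int_{|w|\leq1}\frac{dA(w)}{|w-w_0|\,|w|\,(1+|\log|w||)^2}
$$
is bounded uniformly in $w_0$. Indeed, the region $|w-w_0|\leq|w_0|/2$ contributes at most $2\pi$, and outside it $|w-w_0|\geq|w|/3$. Thus $|f_1|\leq C''$, with $C''$ independent of the fixed coordinates.

The function $f-f_1$ is holomorphic on the punctured disc and is $o(|w|^{-1})$. So its singularity is removable, and the maximum principle yields
$$
\sup_{0<|w|\leq r}|f|\leq\sup_{|w|=r}|f|+2C''.
$$
We apply this to $s_1,s_2,s_3$ in turn. It follows that $\sup_\cR|f|$ exceeds the maximum of $|f|$ on the compact torus $\{\sigma_1=\sigma_2=\frac25,\ \sigma_3=0\}$ by at most $6C''$.
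\end{proof}

\subsection{The residue}
We define the residue of $v$ along the diagonal by
$$
g=(zv)\big|_{z=0}=\sum_{a=1}^{k-1}g_a(\tau_1,\tau_2)\,t_1^{a-1}t_2^{b-1}.
$$

\begin{proposition}\label{prop:residue}
We have $g_a\in M_{a-1/2}(\rho_1)\otimes M_{b-1/2}(\rho_1)$. In particular $g_a=0$ unless $a,b\geq4$ are even. Moreover, there is a real constant $c_k\neq0$ such that
$$
\|\omega\|^2=c_k\sum_a\pair{\Theta_{F,a},g_a}.
$$
\end{proposition}

\begin{proof}
Near $z=0$ the section $zv$ is smooth and $\dbar(zv)=z\omega$. So $g$ is holomorphic. The coordinate $z$ has weight $-1$ for each of the two copies of $\SL_2(\ZZ)$. Hence $g_a$ has weight $\frac32+(a-1)-1=a-\frac12$ in $\tau_1$, and similarly $b-\frac12$ in $\tau_2$. It is bounded for $y_1,y_2\geq1$ by \eqref{eq:Taylor} and Proposition \ref{prop:bounded}. This proves the first claim.

By Lemma \ref{lem:h} and Proposition \ref{prop:bounded}, we have $|v|\leq C(1+\sigma)^N|1-\e(z)|^{-1}$ on $\cF$. Therefore $|v||\omega|$ is integrable on $\Gamma\backslash\HH_2$. We choose smooth compactly supported functions $0\leq\psi_n\leq1$ on $\Gamma\backslash\HH_2$ with $|d\psi_n|\leq1$, which are eventually equal to $1$ on each compact set. By \eqref{eq:harmonic} we have $|\dbar^*(\psi_n\omega)|\leq C|d\psi_n||\omega|$. Dominated convergence gives
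\begin{equation}\label{eq:Stokes}
\pair{v,\dbar^*(\psi_n\omega)}\longrightarrow0.
\end{equation}

The left side is the pairing of the current $\dbar v$ with $\psi_n\omega$. Near $z=0$ this current is $\omega+\pi g\,\delta(z)\,d\bar z$. On $z=0$ the forms $d\bar\tau_1,d\bar z,d\bar\tau_2$ are orthogonal, and $|d\bar z|^2$ is a constant multiple of $y_1y_2$. By \eqref{eq:components}, the coefficient of $d\bar z$ in $\omega$ is
$$
-\frac2{y_1y_2}\,\partial_{t_1}\partial_{t_2}\Theta_F
=-\frac{2k(k-1)}{y_1y_2}\sum_a\binom{k-2}{a-1}\Theta_{F,a}\,t_1^{a-1}t_2^{b-1}.
$$
The monomials are orthogonal there, and in $\cV$ they have
$$
|t_1^{a-1}t_2^{b-1}|^2=\binom{k-2}{a-1}^{-1}y_1^{a+1/2}y_2^{b+1/2}.
$$
The binomial coefficients cancel, and $d\mu$ contributes $(y_1y_2)^{-3}$. So the part of the current supported on $\cH$ contributes a non-zero real multiple of
$$
\sum_a\int_{(\SL_2(\ZZ)\backslash\HH)^2}\psi_n\,\bigl(g_a\cdot\overline{\Theta_{F,a}}\bigr)\,y_1^{a-1/2}y_2^{b-1/2}\,\frac{dA(\tau_1)}{y_1^2}\frac{dA(\tau_2)}{y_2^2}.
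$$
This sum tends to $\sum_a\pair{g_a,\Theta_{F,a}}$, while $\pair{\omega,\psi_n\omega}$ tends to $\|\omega\|^2$. The formula follows from \eqref{eq:Stokes} by complex conjugation.
\end{proof}

To handle the non-cuspidal products, we need a relation among the constant terms of the $g_a$. It is the three-term relation familiar from double Eisenstein series (see \cite{GKZ06}). Let $\beta_a\,\fe_0\otimes\fe_0$ be the constant term of $g_a$. Let $G_a$ be the elliptic Eisenstein series of weight $a$ whose coefficient of $\e(\tau)$ is $1$.

\begin{lemma}\label{lem:constant}
The elliptic modular form $\sum_a\beta_aG_aG_b$ is a multiple of $G_k$.
\end{lemma}

\begin{proof}
Let $v^0$ be the component of $v$ as in (W2). If $\chi_5(X+iY)\neq0$ for all $X$, we let $\bar v(Y;t)$ denote the average of $v^0(X+iY;t)$ over $X$ modulo $1$. The corresponding average of $\omega$ is zero because $\Theta_F$ is cuspidal. So $\bar v$ is holomorphic in $Z$ and independent of $X$, that is, locally constant.

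By Lemma \ref{lem:h}, the average $\bar v$ is defined on the connected set $\Sigma=\{\sigma_1,\sigma_2>R,\ \sigma_3>0\}$. Let $C(t)\in\CC[t]_{k-2}$ be its value there. We put
$$
A=\begin{pmatrix}0&-1\\1&-1\end{pmatrix},\qquad \varepsilon=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.
$$
The matrix $A$ permutes the $\sigma_i$ cyclically, so $A\Sigma A^T$ meets $\Sigma$. By (W2) we get $C(At)=C(t)$. Again by (W2), the value of $\bar v$ on $\varepsilon\Sigma\varepsilon$ is $C(\varepsilon t)$.

Now let $y_1,y_2$ be large. We apply the Cauchy--Pompeiu formula in $z$ to a thin rectangle $|\operatorname{Re}z|\leq\frac12$, $|y_{12}|\leq\delta$, and we average over the real parts of $\tau_1$ and $\tau_2$. The only pole is $z=0$, the vertical sides cancel, and the area term vanishes by cuspidality. We obtain
\begin{equation}\label{eq:three}
2\pi i\sum_a\beta_a\,t_1^{a-1}t_2^{b-1}=C(\varepsilon t)-C(t).
\end{equation}

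Let $f$ be an elliptic cuspidal eigenform of weight $k$, and let $r_n(f)=\int_0^{i\infty}f(\tau)\tau^nd\tau$. Let $\bar C$ be obtained from $C$ by conjugating its coefficients. The differential $f(\tau)\bar C(\tau,1)d\tau$ is invariant under $A$, which permutes the cusps $\infty,0,1$ cyclically. Its integrals over the three sides of this triangle are equal and have sum zero, so each is zero. The same argument applies to $\bar C(\varepsilon t)$ and the triangle $\infty,0,-1$. By \eqref{eq:three} we conclude that $\sum_a\bar\beta_a\,r_{a-1}(f)=0$.

Rankin's formula states that $\pair{f,G_aG_b}=c(f)\,r_{a-1}(f)$ for even $a,b\geq4$, with $c(f)$ independent of $a$ (see \cite{KZ84,Zag91}). Hence $\sum_a\beta_aG_aG_b$ is orthogonal to all cusp forms.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proposition}\label{prop:detect}
For every $F\in S_k^\circ$ there is a cusp form $G\in P_k$ with $\pair{F,G}=\|\omega\|^2$.
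\end{proposition}

\begin{proof}
We write $g_a$ as a finite sum $\sum_{m,n}c_a(m,n)\,\cP_{a,m}\otimes\cP_{b,n}$. Then $c_a(0,0)=\beta_a$. By Proposition \ref{prop:Oda}, the form
$$
G'=c_k(2\pi)^{-k}\sum_a(a-1)!\,(b-1)!\sum_{m,n}c_a(m,n)\,\Omega_{a,m}\Omega_{b,n}
$$
lies in $P_k$. Propositions \ref{prop:seesaw} and \ref{prop:residue} give $\pair{F,G'}=\|\omega\|^2$.

The Siegel operator $\Phi$ kills $\Omega_{a,m}$ for $m>0$, and it sends $(a-1)!\,\Omega_{a,0}$ to $2(2\pi i)^aG_a$. So $\Phi(G')$ is a multiple of $\sum_a\beta_aG_aG_b$. By Lemma \ref{lem:constant}, we can subtract a multiple of $E_k$ from $G'$ to get a cusp form $G\in P_k$. This does not change the Petersson product with $F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MTH}]
Let $N_k^\perp$ be the orthogonal complement of $N_k$ in $M_k$. If $F\in N_k$, then $F$ is orthogonal to $\cM_k$, and $\Theta_F=0$ by Proposition \ref{prop:kernel}. By Propositions \ref{prop:Oda} and \ref{prop:seesaw}, it is orthogonal to $\cM_a\cM_b$ for all $a,b\geq4$. Thus $P_k\subset N_k^\perp$.

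Conversely, let $F\in S_k$ be orthogonal to $P_k\cap S_k$. Then $F\in S_k^\circ$, and $\omega=0$ by Proposition \ref{prop:detect}. So $\Theta_F=0$, and $F\in N_k$ by Proposition \ref{prop:kernel}. This proves that $P_k\cap S_k=N_k^\perp\cap S_k$.

Finally, $\Phi(P_k)$ contains $G_k$ and all products $G_aG_b$ with $a,b\geq4$. These span $M_k(\SL_2(\ZZ))$ by \cite{KZ84}. Hence $P_k+S_k=M_k$, and therefore $P_k=N_k^\perp$.
\end{proof}

Theorem \ref{MTH} turns the vanishing of central values into linear algebra over $\QQ$, since $\dim P_k$ is the rank of a matrix of rational Fourier coefficients.

\begin{corollary}
Let $k\geq4$ be even.
\begin{enumerate}
\item The space $P_k$ is Hecke stable, and its codimension in $M_k$ is $\dim N_k$. In particular, Conjecture \ref{conj} holds in weight $k$ if and only if $L(\frac12,F)\neq0$ for every eigenform $F\in S_k^\circ$.
\item If $k\leq172$, then $L(\frac12,F)\neq0$ for every eigenform $F\in S_k^\circ$.
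\item If the forms in $S_k^\circ$ with rational coefficients make up an irreducible Hecke module, then Conjecture \ref{conj} holds in weight $k$.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (1) is immediate, and part (2) follows from it and Raum's computation \cite{Rau10}. For part (3) we may assume that $k\geq20$, since $S_k^\circ=0$ otherwise. We multiply $\chi_5^2\in\cM_{10}$ by a non-zero cusp form in $\cM_{k-10}$. The product is a non-zero cusp form in $P_k$ whose first Fourier--Jacobi coefficient vanishes, so it is not a Maass lift. Hence $P_k\cap S_k^\circ\neq0$. This space is Hecke stable and defined over $\QQ$, so it equals $S_k^\circ$.
\end{proof}

\begin{remark}
Let $F\in S_k^\circ$ be an eigenform, and let $D<0$ be a fundamental discriminant. Suppose that the sum of the Fourier coefficients of $F$ over the $\SL_2(\ZZ)$-classes of discriminant $D$ is non-zero. Then $L(\frac12,F)\neq0$ by B\"ocherer's conjecture, which was proved by Furusawa and Morimoto \cite{FM21}. So one non-zero sum of this kind is enough for $F$ to be a linear combination of products of at most two Maass lifts.
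\end{remark}

\begin{remark}
The exponent in \eqref{eq:L2} is confined to a narrow range. With the weight $\|\chi_5\|^{2\alpha}$, the curvature in Proposition \ref{prop:primitive} is positive when $\frac32-3+5\alpha>0$. The singularities in Proposition \ref{prop:bounded} are removable when $\alpha/2<\frac14$. So the argument needs $\frac3{10}<\alpha<\frac12$, and we took $\alpha=\frac25$. For the paramodular group of level $N$ the number $\frac14$ becomes $\frac1{4N}$, and the range is empty when $N\geq2$.
\end{remark}

\begin{thebibliography}{GPSR87}

\bibitem[BvI26]{BvI26} H. Bachmann and J.-W. M. van Ittersum, \emph{An elementary proof that the space of modular forms is spanned by products of at most two Eisenstein series}, arXiv:2611.36045.

\bibitem[Bor98]{Bor98} R. E. Borcherds, \emph{Automorphic forms with singularities on Grassmannians}, Invent. Math. \textbf{132} (1998).

\bibitem[BG01]{BG01} L. A. Borisov and P. E. Gunnells, \emph{Toric modular forms and nonvanishing of $L$-functions}, J. Reine Angew. Math. \textbf{539} (2001).

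\bibitem[Dem12]{Dem12} J.-P. Demailly, \emph{Complex analytic and differential geometry}, Institut Fourier, 2012.

\bibitem[EZ85]{EZ85} M. Eichler and D. Zagier, \emph{The theory of Jacobi forms}, Progr. Math. \textbf{55}, Birkh\"auser, 1985.

\bibitem[FM21]{FM21} M. Furusawa and K. Morimoto, \emph{Refined global Gross--Prasad conjecture on special Bessel periods and B\"ocherer's conjecture}, J. Eur. Math. Soc. \textbf{23} (2021).

\bibitem[GQT14]{GQT14} W. T. Gan, Y. Qiu and S. Takeda, \emph{The regularized Siegel--Weil formula (the second term identity) and the Rallis inner product formula}, Invent. Math. \textbf{198} (2014).

\bibitem[GT16]{GT16} W. T. Gan and S. Takeda, \emph{A proof of the Howe duality conjecture}, J. Amer. Math. Soc. \textbf{29} (2016).

\bibitem[GKZ06]{GKZ06} H. Gangl, M. Kaneko and D. Zagier, \emph{Double zeta values and modular forms}, in: Automorphic forms and zeta functions, World Scientific, 2006.

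\bibitem[GPSR87]{GPSR87} S. Gelbart, I. Piatetski-Shapiro and S. Rallis, \emph{Explicit constructions of automorphic $L$-functions}, Lecture Notes in Math. \textbf{1254}, Springer, 1987.

\bibitem[GN97]{GN97} V. A. Gritsenko and V. V. Nikulin, \emph{Siegel automorphic form corrections of some Lorentzian Kac--Moody Lie algebras}, Amer. J. Math. \textbf{119} (1997).

\bibitem[Har90]{Har90} M. Harris, \emph{Automorphic forms of $\bar\partial$-cohomology type as coherent cohomology classes}, J. Differential Geom. \textbf{32} (1990).

\bibitem[Igu62]{Igu62} J. Igusa, \emph{On Siegel modular forms of genus two}, Amer. J. Math. \textbf{84} (1962).

\bibitem[Kli90]{Kli90} H. Klingen, \emph{Introductory lectures on Siegel modular forms}, Cambridge Univ. Press, 1990.

\bibitem[KZ84]{KZ84} W. Kohnen and D. Zagier, \emph{Modular forms with rational periods}, in: Modular forms (Durham, 1983), Horwood, 1984.

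\bibitem[NPS13]{NPS13} H. Narita, A. Pitale and R. Schmidt, \emph{Irreducibility criteria for local and global representations}, Proc. Amer. Math. Soc. \textbf{141} (2013).

\bibitem[Oda77]{Oda77} T. Oda, \emph{On modular forms associated with indefinite quadratic forms of signature $(2,n-2)$}, Math. Ann. \textbf{231} (1977).

\bibitem[OO67]{OO67} K. Okamoto and H. Ozeki, \emph{On square-integrable $\bar\partial$-cohomology spaces attached to hermitian symmetric spaces}, Osaka J. Math. \textbf{4} (1967).

\bibitem[PS83]{PS83} I. Piatetski-Shapiro, \emph{On the Saito--Kurokawa lifting}, Invent. Math. \textbf{71} (1983).

\bibitem[Prz96]{Prz96} T. Przebinda, \emph{The duality correspondence of infinitesimal characters}, Colloq. Math. \textbf{70} (1996).

\bibitem[Rau10]{Rau10} M. Raum, \emph{Efficiently generated spaces of classical Siegel modular forms and the B\"ocherer conjecture}, J. Aust. Math. Soc. \textbf{89} (2010), arXiv:1002.3883.

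\bibitem[Wei09]{Wei09} R. Weissauer, \emph{Endoscopy for $\mathrm{GSp}(4)$ and the cohomology of Siegel modular threefolds}, Lecture Notes in Math. \textbf{1968}, Springer, 2009.

\bibitem[Yam14]{Yam14} S. Yamana, \emph{$L$-functions and theta correspondences}, Invent. Math. \textbf{196} (2014).

\bibitem[Zag91]{Zag91} D. Zagier, \emph{Periods of modular forms and Jacobi theta functions}, Invent. Math. \textbf{104} (1991).

\end{thebibliography}

\end{document}
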